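\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Lin}{{\mathcal L}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\Con}{{\mathcal C}}
\newcommand{\resto}{{\mathcal R}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\eps}{\varepsilon}
\def\im{{\rm i}}
\numberwithin{equation}{section}

\begin{document}

\title{Inelasticity of the collisions of ground states of the
$L^2$ subcritical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
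\maketitle

\begin{abstract}
We consider the focusing pure power NLS in $\R^d$, $d\ge1$, for all
powers with stable ground states, except the integrable one. We prove
that a collision of ground states of pairwise different sizes is never
elastic. More precisely, the Martel--Merle solution which is a pure sum
of $N\ge 2$ such ground states at $t=-\infty$ sends, for every
$\Lambda$, a positive amount of mass to infinity at speed larger than
$\Lambda$. The distinct velocities, the positions and the phases are
arbitrary, and there is no spectral or Fermi golden rule hypothesis.
The radiation is produced long before the collision, at points where the
tails of two ground states cancel. Its amplitude is an explicit Fourier
transform, which vanishes only if the nonlinearity is a polynomial.
\end{abstract}

\section{Introduction}

The subject of this paper is the focusing nonlinear Schr\"odinger
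equation (NLS)
\begin{equation}\label{NLS}
\im u_t=-\Delta u-F(u),\qquad F(u)=|u|^{p-1}u,\qquad
(t,x)\in\R\times\R^d,
\end{equation}
with $1<p<1+4/d$. This is the range in which the ground states are
orbitally stable \cite{CL,W2}. Given finitely many ground states with
different velocities, Martel and Merle \cite{MM1} constructed a solution
converging to their sum as $t\to-\infty$, a so called pure
multi-soliton. The collision is elastic if the same solution is also a
pure multi-soliton as $t\to+\infty$. For $d=1$ and $p=3$ all collisions
are elastic \cite{ZS}. It has long been expected that this is due to
integrability alone, and that in all other cases part of the mass is
radiated. We prove this in every dimension, for every other power in the
above range, and for any number of ground states of pairwise different
sizes.

The question belongs to the same circle of ideas as the asymptotic
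stability of ground states. In both problems one wants to know that a
localized motion which is not a solitary wave must radiate. Near one
ground state the mechanism is the nonlinear Fermi golden rule of Sigal
\cite{Si}, Buslaev and Perelman \cite{BP} and Soffer and Weinstein
\cite{SW}. Cuccagna \cite{Cu} showed that, thanks to the hamiltonian
structure, the relevant coefficients are squared norms of Fourier
transforms restricted to spheres. That they are not zero is a hypothesis
in \cite{Cu}, and it is the point at which integrable and nonintegrable
equations have to be told apart. The pure power \eqref{NLS} and moving
ground states are left aside in \cite{Cu}, where the interaction of
solitons is indicated as a field of application. Here we deal with the
pure power, with moving ground states and with their interaction, and we
prove the nonvanishing that we need.

Inelasticity has been proved for few equations. For the quartic KdV
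equation, Martel and Merle treated a large soliton against a small one
\cite{MM2}, two nearly equal solitons \cite{MM3}, and an explicit range
of speeds \cite{MM4}. Mu\~noz \cite{Mu} treated small solitons for
general KdV nonlinearities. For the energy critical wave equation in
dimension 5 see \cite{MM5}. What we know of for the NLS is one
dimensional and perturbative. Perelman \cite{Pe} describes, on a long
time interval, the splitting of a small soliton by a large one. Moutinho
\cite{Mo} shows that slow collisions of equal solitons are elastic up to
a very small error. The results on general large solutions, from Tao
\cite{T} to the recent \cite{J,HJW}, separate the radiation from the
rest of the solution, but do not show that there is any radiation. To
our knowledge, inelasticity was not known for any equation \eqref{NLS}.

We take from \cite{MM4,MM5} the general plan, which avoids describing the
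collision. One shows that a solution without radiation at $t=+\infty$
has small spatial tails at all times, and one contradicts this by a
computation at very negative times. The source of radiation that we use
is of a different kind. Between two distant ground states there is a
place where their tails have the same modulus. If the ground states have
different sizes, the relative phase at that place rotates. So the sum
vanishes periodically in time: at a point if $d=1$, while if $d\ge2$ a
vortex is created or annihilated. Now $F$ is not smooth at $0$. That this
limits the regularity of solutions at their zeros is known, see
\cite{CDW}. We show that each of the above events emits a wave whose
spectrum decays only like a power of the frequency. The amplitude is
exponentially small in $|t|$, and in general it is much smaller than the
other effects of the interaction. But the larger effects are smooth, and
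they disappear at frequencies $e^{\eta|t|}$. The resulting Fermi golden
rule coefficient is the Fourier transform of $F$ on $\C=\R^2$. It is
zero exactly when $p$ is an odd integer, and the only such case with
$p<1+4/d$ is the integrable one.

Section \ref{sec:lin} contains the estimates on the linearization,
which use the localized energy of \cite{MM1,MMT}. In Section
\ref{sec:split} we isolate the nonsmooth part of the interaction.
Section \ref{sec:tails} is the only one in which positive times appear.
It uses virial identities with convex weights, in the tradition of
\cite{Gr,MMT}. In Section \ref{sec:zeros} we locate the zeros, and in
Section \ref{sec:disp} we compute the radiation. Our method does not
cover two ground states of the same size, nor smooth nonlinearities. See
the remarks at the end.

\section{Statement of the main result}

Let $\phi$ be the positive radial $H^1$ solution of
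$-\Delta\phi+\phi=\phi^p$, and let
$\phi_\omega=\omega^{1/(p-1)}\phi(\sqrt\omega\,\cdot)$. For
$j=1,\dots,N$ we fix $\omega_j>0$, $v_j,D_j\in\R^d$ and
$\gamma_j\in\R$. We set $\kappa_j=\sqrt{\omega_j}$ and
\[
R_j=e^{\im\theta_j}\phi_{\omega_j}(x-v_jt-D_j),\qquad
\theta_j=\tfrac12v_j\cdot x+\big(\omega_j-\tfrac14|v_j|^2\big)t+\gamma_j,
\qquad R=\sum_jR_j.
\]
Our hypotheses are the following.

\begin{itemize}
\item[(H1)] $d\ge1$, $1<p<1+4/d$ and $p\ne3$.
\item[(H2)] $N\ge2$, and the $v_j$ are pairwise distinct.
\item[(H3)] $\omega_j\ne\omega_l$ for each pair $j\neq l$ which realizes
the minimum
\begin{equation}\label{sigma0}
\sigma_0=\min_{j\ne l}\frac{\kappa_j\kappa_l}{\kappa_j+\kappa_l}\,|v_j-v_l| .
\end{equation}
\item[(H4)] $u\in C(\R,H^1)$ solves \eqref{NLS}, and there are
$C,c>0$ such that $\|u(t)-R(t)\|_{H^1}\le Ce^{-c|t|}$ for $t\le0$.
\end{itemize}

\begin{remark}
The condition $p\ne3$ is a restriction only for $d=1$. Hypothesis (H3)
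holds whenever the $\omega_j$ are pairwise distinct. Under (H1) all
$H^1$ solutions are global and bounded in $H^1$, see \cite{Ca}. Under
(H1)--(H2) a solution satisfying (H4) exists for all values of the
parameters, by Theorem 1 of \cite{MM1} and time reversal.
\end{remark}

\begin{theorem}\label{th:main}
Assume (H1)--(H4). Then for every $\Lambda>0$
\begin{equation}\label{main}
\liminf_{t\to+\infty}\int_{|x|\ge\Lambda t}|u(t,x)|^2\,dx>0 .
\end{equation}
\end{theorem}

\begin{corollary}
Assume (H1)--(H4). Let $w_1(t),\dots,w_K(t)$ range in a compact subset
of $L^2$, and let $y_k(t)=O(t)$. Then
\[
\liminf_{t\to+\infty}\Big\|u(t)-\sum_{k=1}^Kw_k(t,\cdot-y_k(t))\Big\|_{L^2}>0.
\]
In particular, $u$ does not approach any finite sum of solitary waves
as $t\to+\infty$, not even in $L^2$ and along a sequence of times.
\end{corollary}

The corollary follows by taking $\Lambda>\max_k\limsup|y_k(t)|/t$ in
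\eqref{main}. Together with \cite{ZS}, it shows that for $p<1+4/d$ two
ground states of different sizes collide elastically if and only if
$(d,p)=(1,3)$. The theorem applies also when the ground states never
come close to each other.

We fix some notation. We write $\langle f,g\rangle=\Re\int f\overline g\,dx$.
The letter $c$ denotes small positive constants, and $M$ an arbitrarily
large exponent on which the implicit constants may depend. The
differentials of $F$ are taken in the real sense. Let
$q=\frac{4(p+1)}{d(p-1)}$. Then $(q,p+1)$ is an admissible pair, and
$q>p+1$. On the time interval $[t-1,t]$ we use the Strichartz spaces
\[
X(t)=L^\infty L^2\cap L^qL^{p+1},\qquad
X'(t)=L^1L^2+L^{q'}L^{(p+1)/p}.
\]
We have
\begin{equation}\label{holder}
\big\||f|^\mu w\big\|_{X'(t)}\lesssim\|f\|_{X(t)}^\mu\|w\|_{X(t)}
\qquad\text{for }0\le\mu\le p-1 .
\end{equation}
For $\mu=0$ and $\mu=p-1$ this is H\"older's inequality. The general case
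follows from $|f|^\mu\le s^\mu+s^{\mu-p+1}|f|^{p-1}$ with
$s=\|f\|_{X(t)}$. Finally, $P_{>\lambda}$ is a smooth, real and even
Fourier multiplier, rescaled from a fixed one, equal to $0$ for
$|\xi|\le\lambda$ and to $1$ for $|\xi|\ge2\lambda$.

\section{Linearization and set up}\label{sec:lin}

It is classical that $\phi$ is smooth, that $\phi(r)\lesssim e^{-r}$ and
that $\phi'(r)/\phi(r)\to-1$ as $r\to\infty$. By the Riccati equation for
$\phi'/\phi$, all derivatives of $\log\phi$ of order at least one are
bounded. Set $f_j(y)=\kappa_j|y-v_j|$. If $H$ is smooth in
$\C\setminus\{0\}$ and homogeneous of degree $\mu>0$, then
\begin{equation}\label{tails}
|\partial_{t,x}^\alpha H(R_j)|\lesssim|R_j|^\mu\lesssim
e^{-\mu|t|f_j(x/t)}\qquad\text{for $t\le-1$ and all $\alpha$.}
\end{equation}
We denote by $f_{(1)}(y)\le f_{(2)}(y)$ the two smallest of the numbers
$f_j(y)$.

\begin{lemma}\label{lem:geom}
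We have $f_{(2)}\ge\sigma_0$, and the set $\Con=\{f_{(2)}=\sigma_0\}$ is
finite and nonempty. For $y\in\Con$ there are exactly two indexes $j,l$
with $f_j(y),f_l(y)\le\sigma_0$. They realize the minimum
\eqref{sigma0}, we have $f_j(y)=f_l(y)=\sigma_0$, and $y$ lies strictly
between $v_j$ and $v_l$.
\end{lemma}
\proof If $j\ne l$ and $f_j(y),f_l(y)\le\sigma_0$, then
\[
|v_j-v_l|\le|y-v_j|+|y-v_l|\le\sigma_0(\kappa_j^{-1}+\kappa_l^{-1})
\le|v_j-v_l| .
\]
So all these are equalities, and they determine $y$. Conversely, each
minimizing pair gives such a $y$. A point cannot lie strictly between
each two of three points. \qed

\medskip
We call $\Con$ the set of contact points. We set
\[
\eps=u-R,\qquad \V=\sum_jF'(R_j),\qquad \Lin=\im\partial_t+\Delta+\V .
\]
The operator $\V$ is symmetric for $\langle\ ,\ \rangle$. It has the
form $\V w=V_1w+V_2\overline w$, with $V_1,V_2$ bounded together with
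all their derivatives. We have
\begin{equation}\label{eqeps}
\Lin\eps=-\Big(F(u)-\sum_jF(R_j)-\V\eps\Big).
\end{equation}

\begin{lemma}\label{lem:duhamel}
Let $\delta>0$. Let $\Lin w=G$ for $t\le0$, with $\|w(t)\|_{L^2}$
decaying exponentially as $t\to-\infty$. Then for $t\le0$
\[
\|w\|_{X(t)}\le C_\delta\sum_{n\ge0}e^{\delta n}\|G\|_{X'(t-n)} .
\]
\end{lemma}
\proof Let $U(t,s)$ be the propagator of $\Lin w=0$. Since $\V$ is
bounded, the Strichartz estimates hold for $U$ on unit intervals. By
Duhamel's formula from $-\infty$, it suffices to show, for every
$\delta>0$, that
\begin{equation}\label{prop}
\|U(t,s)\|_{L^2\to L^2}\le C_\delta e^{\delta|t-s|}\qquad
\text{for }t,s\le0.
\end{equation}
The form $\langle\im w,\widetilde w\rangle$ is preserved by $U$. So
the analogue of \eqref{prop} in $H^1$ implies the one in $H^{-1}$, and
then \eqref{prop} by interpolation. We prove the bound in $H^1$, and it
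is enough to do so for $t,s$ very negative.

Fix $j$ and write $w=e^{\im\theta_j}(z_1+\im z_2)(t,x-v_jt-D_j)$. If $\V$
is replaced by $F'(R_j)$, the equation becomes $\dot z_1=L_-z_2$,
$\dot z_2=-L_+z_1$. Here
$L_-=-\Delta+\omega_j-\phi_{\omega_j}^{p-1}$ and
$L_+=-\Delta+\omega_j-p\phi_{\omega_j}^{p-1}$. This system conserves
\begin{align*}
Q_j(w)&=\langle L_+z_1,z_1\rangle+\langle L_-z_2,z_2\rangle\\
&=\int\Big(|\nabla w|^2+\big(\omega_j+\tfrac14|v_j|^2\big)|w|^2
-v_j\cdot\Im(\overline w\nabla w)\Big)dx-\langle F'(R_j)w,w\rangle .
\end{align*}
Consider, for $\omega=\omega_j$,
\[
a_j=\big(\langle z_1,x\phi_\omega\rangle,
\langle z_2,\partial_\omega\phi_\omega\rangle\big),\qquad
b_j=\big(\langle z_1,\phi_\omega\rangle,\langle z_2,\nabla\phi_\omega\rangle\big).
\]
By \cite{W1} and the nondegeneracy of $\phi$ \cite{Kw}, for $p<1+4/d$ we
have $Q_j(w)\gtrsim\|w\|_{H^1}^2$ when $a_j=0$ and $b_j=0$. Hence in
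general $\|w\|_{H^1}^2\lesssim Q_j(w)+C(|a_j|^2+|b_j|^2)$. Recall that
$L_-\phi_\omega=0$, $L_+\nabla\phi_\omega=0$,
$L_+\partial_\omega\phi_\omega=-\phi_\omega$ and
$L_-(x\phi_\omega)=-2\nabla\phi_\omega$. So for a solution of the full
equation $\Lin w=0$ the vectors $a=(a_j)$ and $b=(b_j)$ satisfy
\begin{equation}\label{ab}
|\dot b|\lesssim e^{-c|t|}\|w\|_{L^2},\qquad
|\dot a|\lesssim|b|+e^{-c|t|}\|w\|_{L^2}.
\end{equation}

By convex combinations we construct smooth functions $A(y)$ and $W(y)$,
constant outside a compact set, with
$(A,W)=(\omega_j+\frac14|v_j|^2,v_j)$ near $v_j$ and with
$A-\frac14|W|^2\ge\min_j\omega_j$. Evaluating them at $y=x/t$, we set
\[
Q(t,w)=\int\big(|\nabla w|^2+A|w|^2-W\cdot\Im(\overline w\nabla w)\big)dx
-\langle\V w,w\rangle .
\]
Take a smooth partition $\sum_{j=0}^N\chi_j^2(x/t)=1$. For $j\ge1$, we
ask that $\chi_j=1$ near $v_j$ and that $(A,W)$ be constant on the
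support of $\chi_j$. Then, with $w_0=\chi_0w$,
\[
Q=\sum_{j\ge1}Q_j(\chi_jw)+\int\Big(\big|\nabla w_0-\tfrac\im2Ww_0\big|^2
+\big(A-\tfrac14|W|^2\big)|w_0|^2\Big)dx+O(t^{-2})\|w\|_{L^2}^2 .
\]
So for a fixed large $K$, for $|t|$ large, and uniformly in $\delta\in(0,1)$,
\[
E:=Q+K\big(|a|^2+\delta^{-2}|b|^2\big)\approx
\|w\|_{H^1}^2+\delta^{-2}|b|^2 .
\]
In $\dot Q$, the terms in which a derivative falls on $A$ or $W$ are
$O(|t|^{-1})\|w\|_{H^1}^2$. Each of the other terms contains exactly one
of the $F'(R_j)$. The sum of those containing $F'(R_j)$ vanishes if
$(A,W)$ is replaced by its value at $v_j$, since $Q_j$ is conserved by
the $j$-th system. By \eqref{tails} this sum is
$O(e^{-c|t|})\|w\|^2_{H^1}$. With \eqref{ab} we obtain
\[
|\dot E|\lesssim\big(\delta+|t|^{-1}+\delta^{-2}e^{-c|t|}\big)E .
\]
As $\delta$ is arbitrary, the proof is complete. \qed

\medskip
The next lemma says that the remainder is smaller than the tails at the
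contact points.

\begin{lemma}\label{lem:rate}
There is $\sigma>\sigma_0$ such that
$\|\eps\|_{X(t)}\lesssim e^{-\sigma|t|}$ for $t\le0$.
\end{lemma}
\proof By \eqref{tails},
\[
\Big|F(R)-\sum_jF(R_j)\Big|\lesssim
\exp\Big(-|t|\big((p-1)f_{(1)}+f_{(2)}\big)(x/t)\Big).
\]
By Lemma \ref{lem:geom} the minimum of $(p-1)f_{(1)}+f_{(2)}$ is larger
than $\sigma_0$. So the left hand side is $O(e^{-\sigma|t|})$ in $L^2$
for some $\sigma>\sigma_0$. Let $\mu=\min(1,p-1)$. Then $F'$ is locally
H\"older continuous of exponent $\mu$, so
\[
|F(u)-F(R)-\V\eps|\lesssim\big(e^{-c|t|}+|\eps|^\mu+|\eps|^{p-1}\big)|\eps| .
\]
By (H4) we have $\|\eps\|_{X(t)}\lesssim e^{-c|t|}$. Then by
\eqref{holder} and \eqref{eqeps}
\[
\|\Lin\eps\|_{X'(t)}\lesssim e^{-\sigma|t|}+e^{-c|t|}\|\eps\|_{X(t)} .
\]
By Lemma \ref{lem:duhamel}, a decay rate $s$ for $\|\eps\|_{X(t)}$
improves to $\min(\sigma,s+c)$. Finitely many steps give the result. \qed

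\medskip
Before going on we give a heuristic picture, which is not used in the
proofs. Let $d=1$. Near a contact point $u$ is essentially $R_1+R_2$, of
size $e^{-\sigma_0|t|}$. Around a zero, placed at the origin, this sum is
close to $e^{-\sigma_0|t|}(\alpha t+\beta x)$, where $\alpha,\beta\in\C$
are independent over $\R$. The wave of frequency $k$ emitted by the
source $F(u)$ has amplitude
\[
e^{-p\sigma_0|t|}\iint F(\alpha t+\beta x)\,e^{\im(k^2t-kx)}\,dt\,dx
\approx\Gamma\,e^{-p\sigma_0|t|}\,k^{-2p-4},
\]
with $\Gamma\ne0$ unless $F$ is a polynomial. We have to show that
nothing else cancels this wave, and that it is never absorbed.

\section{Splitting of the nonlinearity}\label{sec:split}

Fix $\chi\in C_c^\infty(\{|y|<1\})$ with $0\le\chi\le1$ and $\chi=1$ for
$|y|\le1/2$. For $\delta>0$ and $y\in\Con$, with $j,l$ the indexes of
Lemma \ref{lem:geom}, we set
\[
\chi_y=\chi\Big(\frac{x/t-y}{\delta}\Big),\qquad G_y=\chi_yF(R_j+R_l).
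\]
At high frequencies these explicit functions are the only sources that
matter.

\begin{proposition}\label{prop:split}
For every sufficiently small $\delta$ there is $c>0$ such that, for
$t\le-1$,
\[
\Lin\eps=-\sum_{y\in\Con}G_y-\resto,\qquad\|\resto\|_{X'(t)}\lesssim1,
\]
and such that for every $\eta>0$
\begin{equation}\label{hf}
\|P_{>\lambda}\resto\|_{X'(t)}\le C_\eta\,e^{-(p\sigma_0+c)|t|}
\qquad\text{for }\lambda\ge e^{\eta|t|}.
\end{equation}
\end{proposition}
\proof All cutoffs in this proof are functions of $x/t$. For $\delta$
small the $\chi_y$ have disjoint supports. There is $c_0=c_0(\delta)>0$
such that $f_{(2)}\ge\sigma_0+2c_0$ on the support of $1-\sum_y\chi_y$.
Let $\widetilde\chi_j$ be a cutoff equal to $1$ on
$\{f_j\le\sigma_0+c_0\}$ and supported in $\{f_j<\sigma_0+2c_0\}$. Set
\[
\chi_j=\Big(1-\sum_y\chi_y\Big)\widetilde\chi_j,\qquad
\chi_\infty=1-\sum_y\chi_y-\sum_j\chi_j .
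\]
On the support of $\chi_j$ we have $f_l\ge\sigma_0+2c_0$ for $l\ne j$. On
the support of $\chi_\infty$ we have $f_l\ge\sigma_0+c_0$ for all $l$.
For $\delta$ small, $\chi_j=1$ on $\{f_j\le\sigma_0/2\}$.

Consider the Taylor polynomial
\[
T_j(w)=\sum_{0\le m<p}\frac1{m!}D^mF(R_j)w^{\otimes m},
\]
whose degree $n$ is at most $4$. The function $D^nF$ is homogeneous of
degree $p-n\in(0,1]$, hence globally H\"older continuous with this
exponent. So $|F(R_j+w)-T_j(w)|\lesssim|w|^p$ for all $w\in\C$. We write
$\resto=\mathcal P+\mathcal E$, where
\begin{align*}
\mathcal P&=\sum_j\chi_jT_j(u-R_j)-\sum_jF(R_j)-\V\eps,\\
\mathcal E&=\sum_y\big(\chi_yF(u)-G_y\big)
+\sum_j\chi_j\big(F(u)-T_j(u-R_j)\big)+\chi_\infty F(u).
\end{align*}

We first estimate $\mathcal E$. Its last two terms are bounded by
$|\eps|^p$ plus $p$-th powers of functions $|R_l|$, each restricted to
$\{f_l\ge\sigma_0+c_0\}$. On the support of $\chi_y$ we have
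$|R_j|+|R_l|\lesssim e^{-(\sigma_0-C\delta)|t|}$, and
\[
|F(u)-F(R_j+R_l)|\lesssim(|R_j|+|R_l|)^{p-1}|w|+|w|^p,\qquad w=u-R_j-R_l .
\]
By Lemmas \ref{lem:geom} and \ref{lem:rate}, the $X(t)$ norm of $w$ on
this support is $O(e^{-\sigma'|t|})$, with $\sigma'>\sigma_0$
independent of the small $\delta$. So for $\delta$ small \eqref{holder}
gives
\begin{equation}\label{estE}
\|\mathcal E\|_{X'(t)}\lesssim e^{-(p\sigma_0+c)|t|}.
\end{equation}

Next, $\mathcal P$ is a polynomial in $(\eps,\overline\eps)$ of degree
less than $p$. By \eqref{tails} its coefficients are bounded in every
$H^s$. The coefficients of degree $0$ and $1$ are sums of terms of two
kinds: $(\chi_j-1)F(R_j)$ and $(\chi_j-1)F'(R_j)$, or terms containing
both $\chi_j$ and some $R_l$ with $l\ne j$. So they are
$O(e^{-c_1|t|})$ in every $H^s$, where
$c_1=\frac14\min(1,p-1)\sigma_0$ does not depend on $\delta$.

In each monomial split every factor $\eps$ into $P_{>\lambda/20}\eps$
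and the rest, which has frequencies at most $\lambda/10$. The term with
only low frequency factors contributes $O(\lambda^{-M}e^{-c_1|t|})$ to
$P_{>\lambda}\mathcal P$, by the smoothness of the coefficients and
Bernstein's inequality. To the other terms we apply \eqref{holder} and
Lemma \ref{lem:rate}. We get
\begin{equation}\label{estP}
\|P_{>\lambda}\mathcal P\|_{X'(t)}\lesssim e^{-c_1|t|}
\big(\|P_{>\lambda/20}\eps\|_{X(t)}+\lambda^{-M}\big).
\end{equation}
In the same way $\|\mathcal P\|_{X'(t)}\lesssim1$. By the same splitting
and the standard commutator estimate,
\[
\|[\V,P_{>\lambda}]\eps\|_{L^2}\lesssim
\lambda^{-1}\|P_{>\lambda/20}\eps\|_{L^2}+\lambda^{-M}\|\eps\|_{L^2}.
\]
Finally we take $\delta$ so small that
$\|G_y\|_{L^2}\lesssim e^{-(p\sigma_0-c_1/2)|t|}$.

Fix $t_1\le-1$ and set
$h(\lambda)=\sup_{t\le t_1}e^{c_1(t_1-t)}\|P_{>\lambda}\eps\|_{X(t)}$.
Then $h\lesssim1$. We apply Lemma \ref{lem:duhamel}, with exponent
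$c_1/2$, to
\[
\Lin P_{>\lambda}\eps=[\V,P_{>\lambda}]\eps
-P_{>\lambda}\Big(\sum_yG_y+\mathcal P+\mathcal E\Big).
\]
This gives
\[
h(\lambda)\lesssim\big(\lambda^{-1}+e^{-c_1|t_1|}\big)h(\lambda/20)
+\lambda^{-M}+e^{-(p\sigma_0-c_1/2)|t_1|}.
\]
Let $\lambda\ge e^{\eta|t_1|}$. After a number of iterations depending
only on $\eta$, and for $M$ large, we obtain
$h(\lambda/20)\le C_\eta e^{-(p\sigma_0-c_1/2)|t_1|}$. Then \eqref{estP}
and \eqref{estE} yield \eqref{hf}. \qed

\section{Solutions without fast radiation}\label{sec:tails}

In this section we suppose that \eqref{main} fails for some $\Lambda$.
We can increase $\Lambda$, so we assume $\Lambda\ge1+\max_j|v_j|$. Our
aim is the following result.

\begin{proposition}\label{prop:tails}
If \eqref{main} fails, there is $C_0$ such that for every $M$
\[
\int_{|x|\ge r}|u(t,x)|^2dx\le C_M\,r^{-M}\qquad
\text{for all $t\in\R$ and $r\ge C_0(1+|t|)$.}
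\]
\end{proposition}

\begin{lemma}\label{lem:moment}
We have $\|xu(t)\|_{L^2}\lesssim1+|t|$ for all $t$. For $t\le-1$,
\[
\|u(t)\|_{H^1(|x|\ge\Lambda|t|)}+
\big\|(|x|-\Lambda|t|)_+u(t)\big\|_{L^2}\lesssim e^{-c|t|}.
\]
\end{lemma}
\proof The bound in $H^1$ follows from (H4) and \eqref{tails}. Let
$m=\min((|x|-\Lambda|t|)_+,K)$. By the local conservation of mass,
\[
\Big|\frac d{dt}\|mu\|_{L^2}^2\Big|\lesssim
\|mu\|_{L^2}\|u\|_{H^1(|x|\ge\Lambda|t|)}
\]
uniformly in $K$. Moreover $\|mu\|_{L^2}\to0$ as $t\to-\infty$. We
integrate and let $K\to\infty$. For $t\ge-1$ we argue in the same way
with $m=\min(|x|,K)$. \qed

\medskip
Since $xu\in L^2$, the virial identity holds for the weights $a(t,x)$
used below, which grow at most like $|x|^{3/2}$. With
$\Xi=(u,-2\im\nabla u)$ and $D^2a$ the space-time Hessian, it reads
\begin{equation}\label{virial}
\frac{d^2}{dt^2}\int a|u|^2=\int D^2a(\Xi,\overline\Xi)-\int\Delta^2a\,|u|^2
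-2\,\frac{p-1}{p+1}\int\Delta a\,|u|^{p+1}.
\end{equation}
The last term has the wrong sign. In order to control it for all
positive times, we first turn our qualitative assumption into a rate.

\begin{lemma}\label{lem:poly}
Let $\Lambda_1=\sqrt d\,(\Lambda+1)$. There is $\gamma\in(0,1)$ such that
$\int_{|x|\ge\Lambda_1t}|u|^2dx\lesssim t^{-\gamma}$ for $t\ge1$.
\end{lemma}
\proof The function $I(t)=\int(x_1-\Lambda t)_+|u|^2dx$ is Lipschitz. For
$T\ge2$ let $\widehat I$ be the affine function equal to $I$ at $0$ and
at $T$. We claim that
\begin{equation}\label{convex}
I\le\widehat I+CT^{1-\gamma}\qquad\text{on }[0,T].
\end{equation}

Let $K\in(0,1]$ and $\ell=K^{-1/3}$. Let $m$ be the convolution of
$s\mapsto s_+$ with a smooth even probability density at scale $\ell$,
supported in $[-\ell,\ell]$. Then $m$ is convex, $0\le m-s_+\le\ell$,
and $m=s_+$ for $|s|\ge\ell$. Also $|m^{(j)}|\lesssim\ell^{1-j}$ for $j\ge1$. Set
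\[
J(t,b)=\int_t^{t+1}\!\!\int m(x_1-\Lambda s-b)|u(s,x)|^2\,dx\,ds,
\]
so that $|J(t,b)-I(t)|\lesssim\ell+|b|$. For $\mu>0$ the function
\[
H(t,b)=J(t,b)-\widehat I(t)-Kb^2-\mu t(T-1-t)
\]
attains its maximum over $[0,T-1]\times\R$ at some point $(t_*,b_*)$.

Suppose $0<t_*<T-1$. Then $\partial_t^2J(t_*,b_*)\le-2\mu$. Comparison
with the points $(t_*,b_*\pm5\ell)$ gives
\[
J(t_*,b_*+5\ell)+J(t_*,b_*-5\ell)-2J(t_*,b_*)\le50K\ell^2 .
\]
The function $m(s+5\ell)+m(s-5\ell)-2m(s)$ is nonnegative, and it is at
least $\ell$ for $|s|\le2\ell$. Hence
\begin{equation}\label{slab}
\int_{t_*}^{t_*+1}\!\!\int_{|x_1-\Lambda s-b_*|\le2\ell}|u|^2\,dx\,ds
\le50K\ell=50K^{2/3}.
\end{equation}
Let $z=\chi_*((x_1-\Lambda t-b_*)/\ell)\,u$, with $\chi_*$ a cutoff equal
to $1$ on $[-1,1]$ and supported in $[-2,2]$. Then
$(\im\partial_t+\Delta+|u|^{p-1})z$ is $O(\ell^{-1})=O(K^{1/3})$ in $L^2$.
By \eqref{slab}, $\|z\|_{L^2}\lesssim K^{1/3}$ at some time in
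$[t_*,t_*+1]$. Recall that $u$ is bounded in $L^{p+1}$ and that $q>2$.
So the Strichartz estimates, applied on a bounded number of short
intervals, give $\|z\|_{X(t_*+1)}\lesssim K^{1/3}$. Since $q>p+1$, it
follows that $\int_{t_*}^{t_*+1}\int|z|^{p+1}\lesssim K^{(p+1)/3}$. The
first term on the right in \eqref{virial} is nonnegative for a convex
weight. So, with $\alpha=\frac13\min(2,p-1)$,
\[
\partial_t^2J(t_*,b_*)\ge-C\big(\ell^{-3}K^{2/3}+\ell^{-1}K^{(p+1)/3}\big)
\ge-C_1K^{1+\alpha}.
\]
This is a contradiction if we choose $\mu=C_1K^{1+\alpha}$.

So $t_*\in\{0,T-1\}$, and then $\max H\le\sup_b(C\ell+C|b|-Kb^2)\lesssim K^{-1}$.
Taking $b=0$ we get $I-\widehat I\lesssim K^{-1}+K^{1+\alpha}T^2$ on
$[0,T]$. The choice $K=T^{-2/(2+\alpha)}$ gives \eqref{convex}, with
$\gamma=\alpha/(2+\alpha)$.

Let $h(t)=(I(t)-I(0))/t$. By \eqref{convex},
$h(t)\le h(T)+Ct^{-\gamma}$ for $2\le t\le T\le2t$. Summing over dyadic
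intervals, the same holds for all $T\ge t$. Since \eqref{main} fails,
Lemma \ref{lem:moment} and the Cauchy--Schwarz inequality give
$h(T_n)\to0$ along a sequence $T_n\to\infty$. So
$I(t)\lesssim t^{1-\gamma}$, and the mass in $\{x_1\ge(\Lambda+1)t\}$ is
$O(t^{-\gamma})$. The same argument applies to each of the $2d$
coordinate directions. \qed

\medskip
\noindent{\it Proof of Proposition \ref{prop:tails}.}
Let $r$ be large. Consider $\rho(t)=r+\Lambda_1t$ for
$t\ge t_r:=-r/(2\Lambda_1)$. Notice that $\rho\ge r/2$ and
$\rho\ge\Lambda_1|t|$. The mass in $\{|x|\ge\rho\}$ is
$O(\rho^{-\gamma/2})$. This follows from Lemma \ref{lem:poly} if
$t\ge\sqrt\rho$, and from Lemma \ref{lem:moment} otherwise. By
interpolation with the $H^1$ bound, there is $\gamma_1\in(0,1/6)$ such
that
\begin{equation}\label{small}
\|u(t)\|_{L^{p+1}(|x|\ge\rho)}^{p-1}\lesssim\beta^6,\qquad
\beta:=\rho^{-\gamma_1}.
\end{equation}

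Let $M\ge6$. Take a convex function $h$, smooth on $(1,\infty)$, with
$h(s)=(s-1)_+^M$ for $s\le2$, with $h''>0$ for $s>1$, and with
$h''(s)=s^{-1/2}$ for $s$ large. For $z\in\R^d$ set
\[
g(z)=h(|z|),\qquad b(z)=\min\big((|z|-1)_+,1\big),\qquad
\chi_*(z)=b^{\frac{M-1}2}\langle z\rangle^{-\frac14}.
\]
Then
\[
\nabla^2g\gtrsim\chi_*^2\,{\rm Id},\quad
\Delta g\lesssim b^{M-2}\langle z\rangle^{-\frac12},\quad
|\Delta^2g|+\chi_*^2+|\nabla\chi_*|^2\lesssim b^{M-4},\quad
g\gtrsim b^M .
\]
These functions are evaluated below at $z=x/\rho$. Set
$y(t)=\int g|u|^2dx$ and $Y=\rho y$.

For the weight $a=\rho\,g(x/\rho)$ we have
$D^2a(\Xi,\overline\Xi)=\rho^{-1}\nabla^2g(\Xi',\overline{\Xi'})$, where
$\Xi'=(-2\im\nabla-\Lambda_1x/\rho)u$. Moreover $|\Xi'|\ge2|\nabla|u||$.
So \eqref{virial} gives
\[
\rho Y''\ge c\int\chi_*^2|\nabla|u||^2-C\rho^{-2}\int b^{M-4}|u|^2
-C\int\Delta g\,|u|^{p+1}.
\]
Distinguishing the cases $b\ge\beta$ and $b<\beta$, we have
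\[
\Delta g\lesssim\beta^{-1}\chi_*^2+\beta^{M-2},\qquad
b^{M-4}\lesssim\beta^{-4}g+\beta^{M-4}.
\]
By H\"older's inequality, the Sobolev embedding and \eqref{small},
\[
\int\chi_*^2|u|^{p+1}\lesssim\beta^6\big\|\chi_*|u|\big\|_{H^1}^2
\lesssim\beta^6\int\big(\chi_*^2|\nabla|u||^2+b^{M-4}|u|^2\big).
\]
For $r$ large the gradient term is absorbed. As $\rho^{-2}\le\beta^5$, we
conclude that
\begin{equation}\label{ode}
Y''\ge-C\rho^{-1}\big(\beta y+\beta^{M-2}\big).
\end{equation}

We have $g\lesssim|z|^{3/2}$, and $g=0$ for $|z|\le1$. So Lemmas
\ref{lem:moment} and \ref{lem:poly} give $y(t)\to0$ as $t\to+\infty$. In
particular $y_*=\sup_{t\ge t_r}y$ is finite and
$\liminf_{t\to+\infty}Y'\le0$. Integrating \eqref{ode} from $t$ to
$+\infty$, we get
\[
Y'(t)\le C\big(r^{-\gamma_1}y_*+r^{-\gamma_1(M-2)}\big).
\]
Since $g\lesssim(|z|-1)_+^2$, Lemma \ref{lem:moment} gives
$Y(t_r)\lesssim e^{-cr}$. One more integration yields
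$y_*\lesssim r^{-\gamma_1}y_*+r^{-\gamma_1(M-2)}$. So
$y_*\lesssim r^{-\gamma_1(M-2)}$ for $r$ large. If $|t|\le r/(2\Lambda_1)$
then $\rho\le3r/2$, and $y(t)$ controls the mass in $\{|x|\ge3r\}$. As
$M$ is arbitrary, the proposition follows. \qed

\section{The zeros of the sum of two ground states}\label{sec:zeros}

Fix a contact point, and relabel its two indexes as $1$ and $2$.
Hypotheses (H1)--(H4), and the validity of \eqref{main} for all
$\Lambda$, are invariant under Galilean and orthogonal transformations.
So we can assume that the contact point is $0$, and that
\[
v_1=\frac{\sigma_0}{\kappa_1}\e_1,\qquad v_2=-\frac{\sigma_0}{\kappa_2}\e_1 .
\]
We write $x=(x_1,x')$. For $d=1$ everything concerning $x'$ is to be
ignored. Let
\[
\zeta=\log\frac{|R_2|}{|R_1|}+\im(\theta_2-\theta_1),\qquad
\text{so that }\ R_1+R_2=R_1(1+e^\zeta).
\]
With $\nu=\frac12|v_1-v_2|$, we have exactly
\begin{equation}\label{imzeta}
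\Im\zeta=\Theta t-\nu x_1+\text{const},\qquad
\Theta=(\omega_2-\omega_1)\Big(1+\frac{\sigma_0^2}{4\omega_1\omega_2}\Big).
\end{equation}
By (H3), $\Theta\ne0$. Let $\kappa=\kappa_1+\kappa_2$. Since
$\phi'/\phi\to-1$, for $t\to-\infty$ and $|x|\le2\delta|t|$ we have
\begin{equation}\label{rezeta}
\nabla\Re\zeta=\kappa\e_1+O(|x/t|)+o(1),\qquad
\partial_t\Re\zeta=O(|x/t|)+o(1).
\end{equation}
For $d=1$ the terms $O(|x/t|)$ are absent. We set
\[
\Pi(t,x_1)=\im\Theta t+(\kappa-\im\nu)x_1 .
\]
This is a real linear isomorphism from $\R^2$ onto $\C$.

\begin{lemma}\label{lem:zero}
Let $\eta>0$ and $\e'\in\R^{d-1}$. There are points $(t_n,x_n)$ with
$t_n\to-\infty$ and $x_n=o(t_n)$, and numbers $k_n\approx e^{\eta|t_n|}$,
with the following properties. In coordinates centered at $(t_n,x_n)$,
write $R_1+R_2=\alpha_nZ_n$, where $\alpha_n=R_1(t_n,x_n)$.
\begin{itemize}
\item[(1)] $|\alpha_n|=e^{-(\sigma_0+o(1))|t_n|}$.
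\item[(2)] $Z_n\to e^{\Pi_0}(1-e^{\Pi})$ in $C^\infty_{loc}$, where
$\Pi_0$ is a linear function of $(t,x_1)$.
\item[(3)] In a fixed neighborhood of the origin, the zero set of $Z_n$ is
a graph $(t,x_1)=(T_n(x'),S_n(x'))$. We have $T_n,S_n\to0$ in
$C^\infty$, $T_n(0)=S_n(0)=0$ and $k_n\nabla T_n(0)\to\e'$.
\end{itemize}
\end{lemma}
\proof We have $\Re\zeta(t,0)=o(t)$. By \eqref{rezeta}, for very negative
$t$ there is a continuous $x(t)=o(t)$ on the axis $\R\e_1$ with
$\Re\zeta(t,x(t))=0$. By \eqref{imzeta},
$\Im\zeta(t,x(t))=\Theta t+o(t)$. So there are $s_n\to-\infty$ with
$e^{\zeta(s_n,x(s_n))}=-1$. Set $k_n=e^{\eta|s_n|}$. For $d=1$ we take
$(t_n,x_n)=(s_n,x(s_n))$.

For $d\ge2$ we move this point by a bounded amount. Let
$r_j=|x-v_jt-D_j|$. Then
\[
\nabla_{x'}\log|R_j|=\frac{\phi'_{\omega_j}(r_j)}{\phi_{\omega_j}(r_j)}\,
\frac{x'-D_j'}{r_j},
\]
and $r_j/|t|\to\sigma_0/\kappa_j$ at bounded distance from
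$(s_n,x(s_n))$. Center the coordinates at $(s_n,x(s_n))$, which does not
change $x'$, and consider the maps
\[
(t,x)\mapsto\Big(\zeta(t,x)-\zeta(0,0),\
|s_n|\Big(\nabla_{x'}\Re\zeta(t,x)+\frac{\Theta\kappa}{\nu k_n}\e'\Big)\Big).
\]
They converge locally uniformly to
\[
\Big(\Pi(t,x_1),\ \frac{\omega_1(x'-D_1')-\omega_2(x'-D_2')}{\sigma_0}\Big).
\]
This is an affine isomorphism, because $\omega_1\ne\omega_2$. By the
Brouwer degree, for $n$ large the maps have a zero in a fixed bounded
set. We take this zero as $(t_n,x_n)$.

Now (1) is clear. On bounded sets around $(t_n,x_n)$ the first
derivatives of $\log R_1$ and of $\zeta$ converge to constants, and the
higher ones are bounded. This gives (2). The implicit function theorem
then gives (3), except for its last claim. For that we differentiate
$\zeta=\text{const}$ along the graph. The imaginary part gives
$\Theta\nabla T_n=\nu\nabla S_n$. The real part then gives, at $x'=0$,
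\[
\Big(\frac{\Theta\kappa}{\nu}+o(1)\Big)\nabla T_n(0)=-\nabla_{x'}\Re\zeta
=\frac{\Theta\kappa}{\nu k_n}\e'. \qquad\qed
\]

\section{Dispersion}\label{sec:disp}

We fix the parameters in the following order. First we choose a unit
vector $\e=(\sqrt{1-|\e'|^2},\e')$ with $|\e'|\le1/10$. If $d\ge2$, we
require that the line $\R\e$ contain no contact point other than $0$.
Next we choose $\delta_1\le1/10$ and $\delta$ so small that Proposition
\ref{prop:split} holds. If $d\ge2$, we also require that the closed
double cone generated by the ball $B(\e,\delta_1)$ stay at distance
larger than $2\delta$ from $\Con\setminus\{0\}$. The exponent $\eta$ is
chosen last.

From now on the coordinates are centered at the point $(t_n,x_n)$ of
Lemma \ref{lem:zero}. We write $k=k_n$ and $\tau=|t_n|$. Let
$\vartheta(t,x)$ be a cutoff equal to $1$ for $|(t,x)|\le r_1$ and
supported in $|(t,x)|\le2r_1$. Here $r_1<1/4$ is so small that (3) of
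Lemma \ref{lem:zero} applies on a neighborhood of this support. Since
$F(\alpha Z)=F(\alpha)F(Z)$, we can define
\[
G^\flat=\vartheta F(R_1+R_2)=F(\alpha_n)\,\vartheta F(Z_n).
\]

\subsection{The Fermi golden rule}

Fix $g\in C_c^\infty(B(\e,\delta_1))$ with $g\ge0$ and $g(\e)>0$, and
consider the free wave
\[
\Psi(t,x)=\int g(\xi/k)\,e^{\im(\xi\cdot x-|\xi|^2t)}\,d\xi .
\]
The next lemma is the only place where we use $p\ne3$.

\begin{lemma}\label{lem:FGR}
There is $\Gamma\ne0$ such that
\[
\iint G^\flat\,\overline\Psi\,dx\,dt=(\Gamma+o(1))\,F(\alpha_n)\,k^{-2p-3}.
\]
\end{lemma}
\proof Away from the origin, the Fourier transform of $F$ on $\C=\R^2$
is smooth and homogeneous of degree $-p-2$. By the covariance of $F$
under rotations, its modulus is $c_p|\Omega|^{-p-2}$. If $c_p=0$, then $F$
is a polynomial, that is, $p$ is an odd integer. This is excluded by
(H1). Hence the Fourier transform of $F(-\Pi(t,x_1))$, with kernel
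$e^{\im(\Omega_0t-\Omega_1x_1)}$, is a function $\mathcal F(\Omega)$ which
is homogeneous of degree $-p-2$ and has no zeros in $\R^2\setminus\{0\}$.

For fixed $x'$, let $H_{n,x'}(t,x_1)$ be the value of $\vartheta F(Z_n)$
at $(t+T_n(x'),x_1+S_n(x'),x')$. Let $\mathcal F_n(\Omega,x')$ be its
Fourier transform. By Lemma \ref{lem:zero}, the functions $H_{n,x'}$ have
uniformly bounded supports and satisfy
$|\partial^\alpha H_{n,x'}|\lesssim|(t,x_1)|^{p-|\alpha|}$. A dyadic
decomposition in $(t,x_1)$ gives
\begin{equation}\label{symbol}
|\partial_\Omega^\alpha\mathcal F_n(\Omega,x')|\lesssim|\Omega|^{-p-2-|\alpha|}
\qquad\text{for }|\Omega|\ge1 .
\end{equation}
If $\lambda_n\to\infty$ and $x_n'\to0$, then
$\lambda_n^pH_{n,x_n'}(\cdot/\lambda_n)\to F(-\Pi)$ locally uniformly.
These functions are $O(|(t,x_1)|^p)$, so they converge also as tempered
distributions. Together with \eqref{symbol} this gives
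\begin{equation}\label{limit}
\lambda_n^{p+2}\mathcal F_n(\lambda_n\Omega,x'_n)\to\mathcal F(\Omega)
\qquad\text{locally uniformly in }\R^2\setminus\{0\}.
\end{equation}

We integrate first in $(t,x_1)$, and we set $\xi=kz$ and $x'=y'/k$. Then
\[
\frac{k^{2p+3}}{F(\alpha_n)}\iint G^\flat\overline\Psi
=\int dy'\int e^{\im\Phi_n}g(z)\,k^{2p+4}
\mathcal F_n\big(k^2|z|^2,kz_1,y'/k\big)\,dz,
\]
where
\[
\Phi_n=|z|^2T-z_1S-z'\cdot y',\qquad T=k^2T_n(y'/k),\qquad S=kS_n(y'/k).
\]
By \eqref{symbol}, the amplitude is bounded together with all its
derivatives in $z$. We have $|S|\le o(1)|y'|$, and on the support of $g$
we have $z_1\ge4/5$ and $|z'|\le1/5$. So
\[
|\nabla_z\Phi_n|=|2Tz-(S,y')|\gtrsim|T|+|y'|,\qquad
\nabla_z^2\Phi_n=2T\,{\rm Id}.
\]
By integration by parts, the inner integral is
$O(\langle y'\rangle^{-M})$ uniformly in $n$. For fixed $y'$, Lemma
\ref{lem:zero} gives $T\to\e'\cdot y'$ and $S\to0$. By \eqref{limit} and
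dominated convergence, the whole expression tends to
\[
\Gamma=\mathcal F(1,0)\int dy'\int
e^{\im(|z|^2\e'-z')\cdot y'}g(z)|z|^{-2p-4}\,dz .
\]
The map $z\mapsto(z_1,z'-|z|^2\e')$ is a diffeomorphism on
$B(\e,\delta_1)$, and its second component vanishes at $\e$. By Fourier
inversion the double integral is the integral of a positive multiple of
$g$ along the curve $z'=|z|^2\e'$, which passes through $\e$. So
$\Gamma\ne0$. \qed

\subsection{Wave packets}

The emitted wave has to cross the ground states. So we need test
functions adapted to $\Lin$. Let $0<r_0\ll r_1$, and let
$a\in C_c^\infty(\{|x|<r_0\})$. For $\xi\in kB(\e,\delta_1)$ set
\[
\Phi=\xi\cdot x-|\xi|^2t,\qquad
\mathcal T_\xi=\{(t,x):|t|\le k^{-1/2},\ |x-2\xi t|\le r_0\}.
\]
We say that a function on $\{|t|\le k^{-1/2}\}$ has order $\mu$ if it is
supported in $\mathcal T_\xi$ and its derivatives
$\partial_t^j\partial_x^\alpha$ are $O(k^{\mu+j})$, uniformly in $n$ and
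$\xi$.

\begin{lemma}\label{lem:WKB}
For every $M$ there is $\psi_\xi=e^{\im\Phi}A+e^{-\im\Phi}B$, with $A$
and $B$ of order $0$, such that $\Lin\psi_\xi=O(k^{-M})$ and, for
$|t|\le k^{-1/2}$,
\begin{equation}\label{compare}
\big\|\psi_\xi(t)-e^{\im t\Delta}(ae^{\im\xi\cdot x})\big\|_{L^2(|x|\le1/2)}
\lesssim e^{-(p-1)\sigma_0\tau/2}+k^{-M}.
\end{equation}
\end{lemma}
\proof This is the usual construction of geometrical optics. We have
\begin{align*}
\Lin\psi_\xi&=e^{\im\Phi}\big[\im(\partial_t+2\xi\cdot\nabla)A+E_1(A,B)\big]
+e^{-\im\Phi}\big[-2|\xi|^2B+E_2(A,B)\big],\\
E_1&=(\Delta+V_1)A+V_2\overline B,\qquad
E_2=(\im\partial_t-2\im\xi\cdot\nabla+\Delta+V_1)B+V_2\overline A .
\end{align*}
Set $A_0=a(x-2\xi t)$, $B_0=0$, and
\[
A_{m+1}=\im\int_0^tE_1(A_m,B_m)\big(s,x-2\xi(t-s)\big)\,ds,\qquad
B_{m+1}=\frac{E_2(A_m,B_m)}{2|\xi|^2}.
\]
By induction, $A_m$ and $B_m$ have order $-m/2$. Let $A$ and $B$ be the
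sums of these terms for $m\le m_0$. Then
\[
\Lin\psi_\xi=e^{\im\Phi}E_1(A_{m_0},B_{m_0})+e^{-\im\Phi}E_2(A_{m_0},B_{m_0})
=O(k^{1-m_0/2}).
\]

The same construction with $\V=0$ gives a function equal to
$ae^{\im\xi\cdot x}$ at $t=0$. By Duhamel's formula it differs from
$e^{\im t\Delta}(ae^{\im\xi\cdot x})$ by $O(k^{-M})$ in $L^2$. At a point
of $\mathcal T_\xi$ with $|x|\le1/2$, the recursion involves $V_1$, $V_2$
and their derivatives only at points with $|x|\le1$. There these
functions are $O(e^{-(p-1)\sigma_0\tau/2})$, by \eqref{tails} and since
$f_j(0)\ge\sigma_0$ for all $j$. This gives \eqref{compare}. \qed

\subsection{Proof of Theorem \ref{th:main}}

Suppose that \eqref{main} fails, so that Proposition \ref{prop:tails}
holds. We call a quantity negligible if it is
$O(e^{-(p\sigma_0+c)\tau})$, uniformly in $\xi$, with $c>0$ independent of
$\eta$. Since $k\approx e^{\eta\tau}$, a term $O(k^{-M})$ with $M$
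arbitrary is negligible. Time integrals involving $\psi_\xi$ are over
$|t|\le k^{-1/2}$.

\medskip
\noindent{\it Step 1: the sources do not radiate.}
We integrate the identity
\[
\frac d{dt}\langle\im\eps,\psi_\xi\rangle
=\langle\Lin\eps,\psi_\xi\rangle-\langle\eps,\Lin\psi_\xi\rangle .
\]
At the times $\pm k^{-1/2}$ the support of $\psi_\xi$ is at distance at
least $k^{1/2}$ from the origin of the original coordinates, and
$k^{1/2}\gg\tau$. So the boundary terms are $O(k^{-M})$, by Proposition
\ref{prop:tails} and \eqref{tails}. The term with $\Lin\psi_\xi$ is
$O(k^{-M})$ by Lemma \ref{lem:WKB}. The function $\psi_\xi$ is bounded in
$L^2\cap L^{p+1}$, and $(1-P_{>k/8})\psi_\xi=O(k^{-M})$ in the same
space. By Proposition \ref{prop:split}, applied with $\eta/2$, the
contribution of $\resto$ is negligible. Hence
\begin{equation}\label{step1}
\sum_{y\in\Con}\int\langle G_y,\psi_\xi\rangle\,dt\quad\text{is negligible.}
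\end{equation}

\noindent{\it Step 2: the other contact points.}
Let $y\in\Con\setminus\{0\}$. If $d\ge2$, then $\mathcal T_\xi$ does not
meet the support of $G_y$ for $n$ large, by the choice of $\e$,
$\delta_1$ and $\delta$.

Let $d=1$, and let $j,l$ be the indexes of $y$. By (H3), formulas
\eqref{imzeta} and \eqref{rezeta} apply to this pair in its own Galilean
frame. So on a neighborhood of the support of $G_y$, the differential of
$\log(R_l/R_j)$ converges uniformly to an isomorphism. It follows that in
this neighborhood $R_j+R_l$ has a bounded number of zeros $(t_*,x_*)$
with $|t_*|\le1$, all with $|x_*|\approx\tau$. It also follows that, near
$t=0$, the ratio $|R_j+R_l|/(|R_j|+|R_l|)$ is bounded below by a multiple
of the minimum between $1$ and the distance to these zeros.

If such a zero is within distance $1/k$ of some $\mathcal T_\xi$, then
$|x_*-2\xi t_*|\le4$. This implies $2kt_*/x_*\in[4/5,5/4]$. For $d=1$ we
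are free to multiply $k_n$ by $2^i$, with $i$ bounded. Each zero excludes
at most one value of $i$. So we can choose $k_n$ such that, for all
$y\neq0$, all these zeros are at distance at least $1/k$ from all the
$\mathcal T_\xi$. Then $|\partial_t^mG_y|\lesssim k^m$ on
$\mathcal T_\xi$. We integrate by parts in $t$, using
$|\partial_t\Phi|\approx k^2$. There are no boundary terms, and each
integration gains $k^{-1}$. So the contribution of $G_y$ to \eqref{step1}
is $O(k^{-M})$.

\medskip
\noindent{\it Step 3: reduction to $G^\flat$.}
For $n$ large, $G_0-G^\flat=(\chi_0-\vartheta)F(R_1+R_2)$ vanishes at the
points of $\mathcal T_\xi$ with $|x|\le r_1/2$. At the other points of
$\mathcal T_\xi$ we have $|x_1|\ge\frac9{10}|x|$, because $r_0\ll r_1$.
Recall that $\Re\zeta=0$ at the origin. If $\delta$ is small,
\eqref{rezeta} then gives $|\Re\zeta|\gtrsim r_1$ at those points which lie
in the support of $\chi_0$. So there $|R_1+R_2|\gtrsim|R_1|+|R_2|$. Hence
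all the derivatives of $G_0-G^\flat$ are bounded on $\mathcal T_\xi$. By
integration by parts in $x$, its contribution to \eqref{step1} is
$O(k^{-M})$. We conclude that $\int\langle G^\flat,\psi_\xi\rangle dt$ is
negligible.

\medskip
\noindent{\it Step 4: conclusion.}
We have $|G^\flat|\lesssim e^{-(p\sigma_0-o(1))\tau}$. So by
\eqref{compare} we can replace $\psi_\xi$ by the free wave
\[
e^{\im t\Delta}(ae^{\im\xi\cdot x})=e^{\im\Phi}(e^{\im t\Delta}a)(x-2\xi t),
\]
with a negligible error. For $|t|\ge k^{-1/2}$ this wave is $O(k^{-M})$
on the support of $G^\flat$. So we can extend the time integral to $\R$.
Using both $a$ and $\im a$, we find that
\[
\iint G^\flat\,\overline{e^{\im t\Delta}(ae^{\im\xi\cdot x})}\,dx\,dt
\quad\text{is negligible.}
\]
Take $a=1$ near $0$, multiply by $g(\xi/k)$ and integrate in $\xi$. We
have $\int g(\xi/k)\,ae^{\im\xi\cdot x}d\xi=a\Psi(0)$, and
$(1-a)\Psi(0)=O(k^{-M})$ in $L^2$. Therefore
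\[
\Big|\iint G^\flat\overline\Psi\,dx\,dt\Big|\lesssim k^d\,e^{-(p\sigma_0+c)\tau},
\]
with $c>0$ independent of $\eta$. On the other hand, by Lemmas
\ref{lem:FGR} and \ref{lem:zero} the left hand side equals
$e^{-(p\sigma_0+o(1))\tau}k^{-2p-3}$. If we choose $\eta<c/(2p+3+d)$, these
two statements are incompatible for $n$ large. This proves Theorem
\ref{th:main}. \qed

\begin{remark}
If $N=2$ and $\omega_1=\omega_2$, then $\Theta=0$ in \eqref{imzeta}. The
relative phase does not rotate, and the zeros of Section \ref{sec:zeros}
are absent. We expect these collisions to be inelastic too, but we have
no proof. For a smooth nonlinearity, as in \cite{Cu}, the zeros are
present but emit no singularity, and the argument gives nothing.
\end{remark}

\begin{remark}
No rate of convergence is assumed at $t=+\infty$. At $t=-\infty$ we use
the exponential rate in (H4), which is the one provided by \cite{MM1}.
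We do not address the question whether every solution converging to $R$
has this rate. See \cite{CF} for uniqueness of multi-solitons in classes
with a rate.
\end{remark}

\begin{remark}
Theorem \ref{th:main} does not describe the mass which escapes. Since
\eqref{NLS} has ground states of arbitrarily small mass, this mass could
a priori be carried by infinitely many small and fast solitary waves,
rather than by a solution of the free equation.
\end{remark}

\end{document}
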